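\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Es}{\mathrm{Es}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\nc}{\nleftrightarrow}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{\bf\large Strict bounds on the growth exponent for loop-erased random walk\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\beta$ be the growth exponent of loop-erased random walk on $\Z^3$. Lawler proved that $\beta\le 5/3$, and Cai recently proved that $\beta\ge 3/2$. We show that neither bound is attained, that is,
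\[
\frac32<\beta<\frac53 .
\]
\end{abstract}

\section{Introduction}

\subsection{Introduction}

Run a simple random walk on $\Z^3$ from the origin until it leaves the ball of radius $n$, and erase its loops in the order in which they appear. How many steps remain? Write $M_n$ for this number. Shiraishi \cite{Shi} proved that the growth exponent
\[
\beta=\lim_{n\to\infty}\frac{\log E(M_n)}{\log n}
\]
of the loop-erased random walk (LERW) exists. Li and Shiraishi \cite{LS} sharpened this to $E(M_n)\asymp n^\beta$. The exponent is also the Hausdorff dimension of Kozma's scaling limit \cite{Koz,ShiH}. Simulations give $\beta=1.62400\pm0.00005$ \cite{Wil2}, and no exact formula is known.

The range stated in \cite{Shi} is $1<\beta\le 5/3$, and it comes from estimates of Lawler \cite{Law}. The upper bound is the Flory prediction for self-avoiding walk, and to our knowledge it has not been improved since \cite{Law}. The lower bound was raised to $1.0001$ by Liu \cite{Liu}, and then to $3/2$ by Cai \cite{Cai}. Thus the best known range is $3/2\le\beta\le5/3$. Our main result improves it at both ends.

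\begin{thm}\label{main}
In three dimensions, $\frac32<\beta<\frac53$.
\end{thm}

The proof excludes each endpoint by contradiction. It gives no numerical value for the distance from $\beta$ to either endpoint.

The value $3/2$ is a threshold for other questions. The spectral dimension of the three-dimensional uniform spanning tree is $6/(3+\beta)$ \cite{ACHS}, so it is strictly smaller than the Alexander--Orbach value $4/3$. Also, $3/2$ is the critical dimension for two independent curves in $\mathbb R^3$ to meet. Cai \cite{Cai} showed that two independent infinite LERWs intersect infinitely often. The strict inequality gives polynomially many intersections at each scale, with probability bounded below.

\begin{cor}\label{cor:int}
There is $c>0$ such that for all large $n$, with probability at least $c$, two independent infinite LERWs on $\Z^3$ started at the origin share at least $cn^{2\beta-3}$ vertices $w$ with $n/3\le|w|<n$.
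\end{cor}

\subsection{Some words about the proofs}

Put $\alpha=2-\beta$. By \cite{Law,Cai} we have $\frac13\le\alpha\le\frac12$, and we must exclude $\alpha=\frac13$ and $\alpha=\frac12$. We work with the uniform spanning tree of a ball of radius $N$ with wired boundary. Removing the boundary vertex leaves a forest. Two neighbouring vertices lie in different trees of this forest with probability of order $N^{-\alpha}$.

Let $X$ be the conditional probability, given a LERW, that an independent walk from the same point avoids it. Then $E(X)\asymp N^{-\alpha}$, and Lawler's bound comes from $E(X^3)\le C/N$. If $\alpha=\frac13$, revealing the LERW scale by scale turns $X/E(X)$ into a martingale that is bounded in $L^2$. We show that at every scale the LERW has a chance of building a barrier that is very hard to cross. Each scale then adds a fixed amount of variance, which is impossible. This part is in the spirit of the strict concavity of the Brownian intersection exponent \cite{LawC}.

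The lower bound needs a different idea. Three neighbouring vertices lie in three different trees with probability at least $c/N$. Cai bounds such a probability by a product of two probabilities for two trees, using Lorentzian polynomials. We study the case of equality in this argument. Give the trees independent uniform colours $1,2,3$. Cai's method yields a quadratic form with one positive eigenvalue, and hence a Hilbert space in which each lattice edge is a vector. If $\alpha=\frac12$, these vectors are bounded on the natural scale. So there is a cube in which their local averages are nearly constant.

This means that the law of the third colour class, seen from a point of the interface between the other two, hardly depends on where that point is. Moving the point from one side of a partition to the other exchanges the roles of the two sides. Consequently the share of space taken by the third colour has a law that is symmetric about $\frac12$. We show that the colours have interchangeable roles and that each of them takes a share bounded away from zero. This contradicts the symmetry.

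\subsection{Structure of the paper}

Section 2 contains estimates on wired spanning trees that hold for any value of $\alpha$. We prove $\beta<5/3$ in Section 3. The quadratic form is constructed in Section 4, and we use it to prove $\beta>3/2$ in Section 5. In Section 6 we deduce Corollary \ref{cor:int} and discuss what remains open.

\subsection{Notation}

Let $B(z,r)=\{x\in\Z^3:|x-z|<r\}$ and $B(r)=B(0,r)$. We also use the shell
\[
\Sh(z,r)=B(z,4r)\setminus B(z,2r).
\]
Radii are at least $1$. The outer vertex boundary of $A$ is $\partial A$, and $\avg_{x\in A}$ is the uniform average over $A$. We write $S$ for simple random walk, $P^x$ for its law from $x$, and $\tau_A$ for its first exit time from $A$.

For a finite set $D\subset\Z^3$, the \emph{wired graph} of $D$ is obtained by identifying all vertices outside $D$ to one vertex $\partial$. Let $T$ be its uniform spanning tree, with law $P_D$. We drop the subscript when $D$ is clear. The \emph{branch} $\gamma_x$ is the path in $T$ from $x$ to $\partial$. As a set, it consists of its vertices in $D$.

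For $A\subset D$, let $T_A$ be the graph on $A$ formed by the edges of $T$ with both endpoints in $A$. Let $\cO_A$ be the $\sigma$-field generated by the states of the edges with no endpoint in $A$. The components of $T_D$ are called \emph{trees}. We write ``$x\nc Y$ in $A$'' if no path of $T_A$ joins $x$ to the vertex or set $Y$, and we omit ``in $A$'' when $A=D$.

Constants $c,C$ are positive and may change from line to line. Numbered constants are fixed. We write $a\asymp b$ if $cb\le a\le Cb$.

\section{Estimates on wired spanning trees}

The goals of this section are Propositions \ref{two} and \ref{three}. The first bounds the probability that a ball meets two trees, uniformly in the configuration inside the ball. The second is a lower bound for three trees.

\subsection{Known results}

We use the following facts on spanning trees, for which see Chapters 4 and 10 of \cite{LP}. Conditioning on the states of some edges gives the uniform spanning tree of the corresponding minor. On any finite connected graph, Wilson's algorithm \cite{Wil} generates the branches in any order, each as the loop-erasure of a walk stopped on hitting the earlier branches or $\partial$.

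Identifying vertices makes the tree stochastically smaller, by the theorem of Feder and Mihail. Hence, if $A\subset D'\subset D$ and $H$ is an increasing event determined by $T_{D'}$, then
\begin{equation}\label{dom}
P_D(H\mid T_A=\omega,\ \cO_{D'})\ge P_{D'}(H\mid T_A=\omega).
\end{equation}
Let $\Delta_D$ be the positive definite graph Laplacian of $D$ with Dirichlet boundary condition. The wired graph has $\det\Delta_D$ spanning trees, and for $\Gamma\subset D$,
\begin{equation}\label{jacobi}
\det\Delta_{D\setminus\Gamma}/\det\Delta_D=\det\big(\Delta_D^{-1}|_{\Gamma\times\Gamma}\big).
\end{equation}
The same statements hold in minors.

We use Harnack's inequality and other standard random walk estimates \cite{LL} freely. In particular, the walk from $x$ hits $B(z,r)$ with probability at most $Cr/|x-z|$. If $|x-z|\ge3r/2$, this probability is at most an absolute constant $\theta<1$.

Take two independent walks from the origin, stopped on leaving $B(n)$. Let $\Es(n)$ be the probability that the second walk, from time $1$ on, avoids the loop-erasure of the first. Let $\Es(m,n)$ be the probability that it avoids the part of this loop-erasure after the last visit to $B(m)$. Corollary 1.3 of \cite{LS} states that
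\begin{equation}\label{es}
\Es(n)\asymp n^{-\alpha},\qquad \Es(m,n)\asymp(m/n)^\alpha\qquad(1\le m\le n).
\end{equation}

\begin{lem}\label{pair}
Let $B(x,R)\subset D$ and $y\in B(x,R)$.
\begin{itemize}
\item[(i)] $P\big(x\nc y\text{ in }B(x,R)\mid\cO_{B(x,R)}\big)\le C(|x-y|/R)^\alpha$.
\item[(ii)] Suppose that $B(x,2R)\subset D$, and let $\lambda$ be $\gamma_x$ up to its first exit from $B(x,R)$. An independent walk from $y$ avoids $\lambda$ until it leaves $B(x,R)$ with probability at most $C(|x-y|/R)^\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $1\le|x-y|\le R/8$. For (i), by \eqref{dom} we may take $x=0$ and $D=B(R)$. By Wilson's algorithm, $0\nc y$ requires the walk from $y$ to avoid, before $\tau_D$, the part of $\gamma_0$ after its last visit to $B(4|y|)$. Harnack's inequality lets us move the starting point from $y$ to $0$. The resulting probability is at most $\Es(4|y|,R)+CR^{-2}$, where the second term allows the two paths to end at the same boundary vertex. Now use \eqref{es}.

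For (ii), suppose that the walk avoids $\lambda$ until it leaves $B(x,R)$. With conditional probability at least $1-\theta$ it never returns to $B(x,R/2)$, and so never visits $\lambda\cap B(x,R/2)$. If we use this walk in Wilson's algorithm after $\gamma_x$, then $x\nc y$ in $B(x,R/2)$. Thus (ii) follows from (i).
\end{proof}

\subsection{Connecting to a dense set}

We next show that a tree is unlikely to miss a fine grid. Suppose that $B(z,4r)\subset D$, and condition on $T_A$ for some $A\subset B(z,r)$, possibly empty. For $\Gamma\subset D$, let $h_\Gamma(x)$ be the probability that the walk on the resulting minor, started at $x$, reaches $\partial$ before $\Gamma$. Then
\begin{equation}\label{sweep}
\max_{B(z,3r)}h_\Gamma\le C\avg_{w\in\Sh(z,r)}h_\Gamma(w).
\end{equation}
Indeed, $h_\Gamma$ is nonnegative and subharmonic, so the left side is at most the maximum over $\partial B(z,3r)$. The lattice is unchanged in the shell, and the mean value inequality applies there. If $\Gamma$ is a union of branches, Wilson's algorithm identifies $h_\Gamma(x)$ with the conditional probability of $x\nc\Gamma$ given these branches.

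\begin{lem}\label{dense}
Let $B(z,5r)\subset D$, $x\in B(z,r)$ and $0<\delta<1$. Suppose that every point of $\Sh(z,r)$ is within distance $\delta r$ of $Y\subset\Z^3$. Then
\[
P\big(x\nc Y\text{ in }B(z,5r)\mid T_{B(z,r)},\ \cO_{B(z,5r)}\big)\le C_1\delta^\alpha .
\]
\end{lem}

\begin{proof}
By \eqref{dom} we may take $D=B(z,5r)$. Apply \eqref{sweep} to the union of the branches from $Y\cap D$. This bounds the probability by $C\avg_{w\in\Sh(z,r)}P(w\nc Y\mid T_{B(z,r)})$. For each such $w$, the ball $B(w,r)$ lies in $D$ and is disjoint from $B(z,r)$. Apply Lemma \ref{pair}(i) in this ball to $w$ and a nearest point of $Y$.
\end{proof}

\begin{cor}\label{grid}
Let $m\le R$ be a positive integer and let $Y$ be a translate of $m\Z^3$ in $\Z^3$. If $B(z,R)\subset D$ and $x\in B(z,m)$, then
\[
P\big(x\nc Y\text{ in }B(z,R)\mid T_{B(z,m)},\ \cO_{B(z,R)}\big)\le C(m/R)^8 .
\]
\end{cor}

\begin{proof}
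Apply Lemma \ref{dense} successively with $r=5^jm$ and $\delta=5^{-j}$, for the integers $j\ge1$ with $5^{j+1}m\le R$. The product of the numbers $C_15^{-j\alpha}$ decays faster than any power of $m/R$.
\end{proof}

The next proof uses finer and finer grids, as in Schramm's finiteness theorem \cite{Sch}.

\begin{lem}\label{count}
Let $K\subset\Z^3$ have diameter at most $10r$, and suppose that $O=\{x:\dist(x,K)<r\}$ is contained in $D$. Given $\cO_O$, the expected number of components of $T_O$ that meet $K$ is at most $C$.
\end{lem}

\begin{proof}
Put $R_k=(2^kr)^{1/2}$ and $Y_k=\{y\in2^k\Z^3:\dist(y,K)\le4R_k\}$. Let $k_1$ be the first $k\ge0$ with $2^k\ge r/25$. Then $K\subset Y_0$, $|Y_{k_1}|\le C$, and $|Y_k|\le C(r/2^k)^3$ for $k<k_1$. If $k<k_1$ and $y\in Y_k$, then $B(y,R_k)\subset O$ and $B(y,R_k)\cap2^{k+1}\Z^3\subset Y_{k+1}$.

For a component meeting $K$, take the largest $k\le k_1$ such that it meets $Y_k$. If $k<k_1$, it contains some $y\in Y_k$ with $y\nc2^{k+1}\Z^3$ in $B(y,R_k)$. By Corollary \ref{grid}, the expected number of components is at most $C+C\sum_{k<k_1}(r/2^k)^3(2^k/r)^4\le C$.
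\end{proof}

\subsection{Two trees after conditioning}

\begin{prop}\label{two}
If $r\le R$ and $B(z,R)\subset D$, then
\[
P\big(B(z,r)\text{ meets at least two trees}\mid T_{B(z,r)}\big)\le C(r/R)^\alpha .
\]
\end{prop}

\begin{proof}
Enlarging $r$ and averaging, we may assume $r\ge10$. We may also assume that $R/r$ is large. Write $P'$ for the measure conditioned on a value of $T_{B(z,r)}$. We first prove that
\begin{equation}\label{twopt}
P'(x\nc y)\le C(r/R)^\alpha\qquad\text{for }x,y\in B(z,r).
\end{equation}
By \eqref{dom}, it is enough to do so for $D=B(z,R)$. Let $k$ be a large constant, and let $b$ be the average of $P'(w\nc w')$ over $w,w'\in\Sh(z,kr)$. Two applications of \eqref{sweep}, with radius $kr$, give $P'(x\nc y)\le Cb$.

Generate $\gamma_w$ first. If $w\nc w'$ and $\gamma_{w'}$ meets $B(z,8r)$, then the walk from $w'$ hits this ball and afterwards avoids $\gamma_w$. By \eqref{sweep}, this event contributes at most $Cb/k$ to $b$. The same holds with $w$ and $w'$ exchanged. Fixing $k$ large, we get
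\begin{equation}\label{bbound}
b\le2\avg_{w,w'}P'\big(w\nc w',\ (\gamma_w\cup\gamma_{w'})\cap B(z,8r)=\emptyset\big).
\end{equation}

Consider a possible pair of disjoint branches that avoid $B(z,8r)$, and let $\Gamma$ be its vertex set. Let $G$ and $G'$ be the inverse Laplacians of $D$ and of the minor. By \eqref{jacobi}, the pair has probability $\det G_{\Gamma\Gamma}$ under $P$ and $\det G'_{\Gamma\Gamma}$ under $P'$. Let $\Sigma$ be the image of $B(z,2r)$ in the minor, and let $G^0=\Delta_{D\setminus B(z,2r)}^{-1}$. Then $G^0_{\Gamma\Gamma}$ is the Schur complement $G'_{\Gamma\Gamma}-G'_{\Gamma\Sigma}(G'_{\Sigma\Sigma})^{-1}G'_{\Sigma\Gamma}$. Therefore
\[
\det G^0_{\Gamma\Gamma}=\det G'_{\Gamma\Gamma}\,\det(I-H),\qquad
H=G'_{\Sigma\Gamma}(G'_{\Gamma\Gamma})^{-1}G'_{\Gamma\Sigma}(G'_{\Sigma\Sigma})^{-1}.
\]
Here $H(a,a')$ is the probability that the walk from $a$ hits $\Gamma$ and then re-enters $\Sigma$ at $a'$, all before reaching $\partial$. The row sums of $H$ are at most $\theta$, and $H(a,a')=0$ unless $a'$ is on the inner boundary of $B(z,2r)$.

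As a function of $a$, $H^j(a,a')$ extends to a nonnegative harmonic function in $B(z,8r)\setminus B(z,r)$. Its values on that inner boundary are therefore comparable, by Harnack's inequality. Hence $\mathrm{tr}\,H^j\le C\theta^j$, and
\[
-\log\det(I-H)=\sum_{j\ge1}j^{-1}\mathrm{tr}\,H^j\le C .
\]
Since $G^0_{\Gamma\Gamma}\le G_{\Gamma\Gamma}$ as quadratic forms, we obtain $\det G'_{\Gamma\Gamma}\le C\det G_{\Gamma\Gamma}$. So we can replace $P'$ by $CP$ in \eqref{bbound}, and Lemma \ref{pair}(i) gives \eqref{twopt}.

We return to a general $D$. Every tree that meets $B(z,r)$ also meets $K=\partial B(z,2r)$. Condition on $T_{B(z,4r)}$, and choose one vertex in each of its components that meet $K$. By \eqref{twopt} with radius $4r$, these vertices fail to lie in one tree with conditional probability at most $C(r/R)^\alpha$ times their number. By Lemma \ref{count}, this number has expectation at most $C$ given $T_{B(z,r)}$.
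\end{proof}

\subsection{A lower bound for three trees}

Define
\[
\pi(R)=\sum_{y,y'}P_{B(R)}(0,y,y'\text{ lie in three different trees}),
\]
where $y,y'$ range over the neighbours of $0$. We bound $\pi(R)$ by summing over the point where two branches merge. A count of this kind also underlies \cite{Cai}.

\begin{prop}\label{three}
For all large $R$, $\pi(R)\ge c/R$.
\end{prop}

\begin{proof}
Let $D=B(M)$ with $M=R/\epsilon$, and take $x$ with $aM\le|x|\le2aM$. By Lemma \ref{pair}(i), if $a$ is a small constant, then $0$ and $x$ are joined in $T_{B(M/2)}$ with probability at least $3/4$. On this event the first vertex $v$ of $\gamma_x$ on $\gamma_0$ lies in $B(M/2)$. The probability that $\gamma_x$ meets $B(4R)$ or that $\gamma_0$ meets $B(x,4R)$ is at most $C\epsilon/a$. Fix $\epsilon$ small. Then, with probability at least $1/2$, the branches merge at a vertex of
\[
V=B(M/2)\setminus\big(B(4R)\cup B(x,4R)\big).
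\]

Fix $v\in V$ and distinct neighbours $y,y'$ of $v$. Suppose that $\gamma_0$ and $\gamma_x$ merge at $v$, entering it from $y$ and $y'$. Delete the edges $vy$ and $vy'$. The result is a spanning tree of the wired graph of $D^*=D\setminus\{0,x\}$ in which the branches from $y$, $y'$ and $v$ leave $D^*$ at $0$, at $x$ and through $\partial D$, respectively. Call this event $H$. The map is injective, and $\det\Delta_{D^*}/\det\Delta_D\le C$ by \eqref{jacobi}. So the merging event has probability at most $CP_{D^*}(H)$.

On $H$, the vertices $v,y,y'$ lie in different components of $T_{B(v,R)}$. By \eqref{dom}, this has $P_{D^*}$-probability at most $\pi(R)$. Condition on $T_{B(v,R)}$, and let $u$ be the maximum, over starting points in $B(v,R)$, of the probability that the walk on the minor leaves $D^*$ at $0$. Stopping the walk on $\partial B(v,2R)$ gives $u\le C/R+\theta u$, so $u\le C/R$. The same bound holds for $x$. Wilson's algorithm now gives $P_{D^*}(H)\le CR^{-2}\pi(R)$. Summing over $v,y,y'$, we find $1/2\le CR\,\pi(R)$.
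\end{proof}

\section{Upper bound for $\beta$}

In this section we prove that $\alpha\ne\frac13$. Let $D=B(N)$, and for $v\in D$ put
\[
X_v=P^v\big(S[1,\tau_D)\cap\gamma_v=\emptyset\big).
\]
The probability is over $S$ only, so $X_v$ is a function of $\gamma_v$. By Wilson's algorithm, $E(X_v)$ is the average of $P(v\nc y)$ over the neighbours $y$ of $v$. Since $D\subset B(v,2N)$, \eqref{dom} and \eqref{es} give
\begin{equation}\label{mean}
E(X_v)\ge cN^{-\alpha}\qquad\text{for }v\in B(N/2).
\end{equation}

\subsection{The third moment}

The following is Lawler's third moment estimate \cite{Law}, in a form suited to the wired graph.

\begin{lem}\label{third}
For every large $N$ there is $z\in B(N/2)$ with $E(X_z^3)\le C/N$.
\end{lem}

\begin{proof}
Let $d(x)$ be the number of edges from $x\in D$ to $\partial$. For $v\in B(N/2)$, let $H(x,v)$ be the probability, given $\gamma_v$, that the walk from $x$ first meets $\gamma_v\cup\{\partial\}$ at $v$. Reversing paths gives $\sum_xd(x)H(x,v)=6X_v$.

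Take $x,x'\in D$ and a walk $S$ from $x'$ independent of $T$. Let $A_v$ be the event that $v\in\gamma_x$ and that $S[0,\tau_D)$ visits $\gamma_v$ exactly once, at $v$. Given $\gamma_v$, its probability is $H(x,v)H(x',v)X_v$. On $A_v$, the vertex $v$ is the last vertex of $\gamma_x$ that lies on $S[0,\tau_D)$. So the events $A_v$ are disjoint. Each forces both $\gamma_x$ and $S$ to reach $B(N/2)$. Multiplying by $d(x)d(x')$ and summing, we get
\[
36\sum_{v\in B(N/2)}E(X_v^3)\le\Big(\sum_xd(x)P^x\big(S[0,\tau_D)\cap B(N/2)\ne\emptyset\big)\Big)^2\le CN^2 .\qedhere
\]
\end{proof}

\subsection{Conditioning on an initial segment}

Fix $z$ as in Lemma \ref{third}, and write $X=X_z$ and $\gamma=\gamma_z$. For $10\le r\le N/100$, let $\eta_r$ be $\gamma$ up to and including its first vertex outside $B(z,r)$. Put
\[
Y_r=r^\alpha P^z\big(S[1,\tau_{B(z,r)}]\cap\eta_r=\emptyset\big).
\]

Let $\eta$ be a possible value of $\eta_r$, with $n$ steps and endpoint $u$, and let $\Gamma\subset D$ be disjoint from $\eta$. We recall two standard facts (see Section 2 of \cite{LS}). First, the probability that the walk from $z$ leaves $D$ before hitting $\Gamma$, and has a loop-erasure starting with $\eta$, equals
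\begin{equation}\label{weight}
6^{-n}F_\eta(D\setminus\Gamma)\,P^u\big(S[1,\tau_D)\cap(\eta\cup\Gamma)=\emptyset\big).
\end{equation}
Here $F_\eta(V)=\prod_{j=0}^nG_{V\setminus\eta[0,j)}(\eta(j),\eta(j))$ is a product of random walk Green's functions, and it increases with $V$. Second, given $\eta_r=\eta$, the rest of $\gamma$ is the loop-erasure of a walk from $u$ conditioned on $S[1,\tau_D)\cap\eta=\emptyset$. This is the domain Markov property.

The next lemma is a variant of Masson's independence up to constants \cite{Mas}.

\begin{lem}\label{cond}
We have $E(Y_r)\le C_2$ and $E(X\mid\eta_r)\le C_3Y_r\,E(X)$.
\end{lem}

\begin{proof}
The first bound is Lemma \ref{pair}(ii). By the strong Markov property and \eqref{sweep},
\[
X\le Cr^{-\alpha}Y_r\avg_{w\in\Sh(z,r)}h_\gamma(w).
\]
In view of \eqref{mean}, it remains to show that $P(w\nc z\mid\eta_r)\le C(r/N)^\alpha$ for $w\in\Sh(z,r)$.

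Let $a$ be the probability that the walk from $u$ leaves $B(z,2r)$ before returning to $\eta$. Taking $\Gamma=\emptyset$ in \eqref{weight} gives $P(\eta_r=\eta)\ge(1-\theta)6^{-n}F_\eta(D)a$. Taking $\Gamma=\gamma_w$ gives
\[
P(\eta_r=\eta,\ w\nc z)\le6^{-n}F_\eta(D)\,a\,E\Big(\max_{\partial B(z,2r)}h_{\gamma_w}\Big).
\]
By \eqref{sweep} and Lemma \ref{pair}(i), the last expectation is at most $C\avg_{w'\in\Sh(z,r)}P(w\nc w')\le C(r/N)^\alpha$.
\end{proof}

\subsection{Building a barrier}

\begin{lem}\label{barrier}
For every $\epsilon>0$ there are $p>0$ and $r_0$, independent of $N$, such that the following holds for $r_0\le r\le N/1000$. Given $\eta_r$, with probability at least $p$,
\begin{equation}\label{bar}
\max_{y\in\partial B(z,r)}P^y\big(S[0,\tau_{B(z,10r)}]\cap\eta_{10r}=\emptyset\big)\le\epsilon .
\end{equation}
\end{lem}

\begin{proof}
We use Wilson's algorithm to lay a chain of short branches along a winding route, and then attach $\gamma$ to the start of the chain. Let $\rho=\lfloor\delta r\rfloor$, where $\delta$ is small and will be chosen in terms of $\epsilon$. We take $r$ so large that $\rho$ is large.

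\emph{The route.} In the lattice $z+10\rho\Z^3$, choose a self-avoiding nearest-neighbour path $v_0,\dots,v_n$, with $n\le C\delta^{-3}$, as follows. It starts on the negative first axis through $z$, at distance about $3r$ from $z$, and runs straight out to the region $\{3.5r\le|x-z|\le5.5r\}$. Inside this region it passes within distance $C_4\rho$ of every point of $\{4r\le|x-z|\le5r\}$, where $C_4\ge10$ is absolute. It then leaves along the positive first axis and ends at distance about $7r$ from $z$. For the middle part, one can separate the strands of a depth-first tour of a spanning tree of a lattice that is coarser by a large constant factor.

For $0\le i<n$, let $O_i$ be the set of lattice points at distance less than $\rho$ from the segment $[v_i,v_{i+1}]$. Let $m_i$ be the midpoint of this segment, and put $O_i'=O_i\setminus B(v_i,2\rho)$. Let
\[
O_n=B(v_n,\rho)\cup\{x\in D:|x-z|>|v_n-z|\}.
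\]
Then $O_i\cap O_j=\emptyset$ for $|i-j|\ge2$, and $O_{i-1}\cap O_i\subset B(v_i,2\rho)$.

\emph{Visible paths.} For $1\le i\le n$, call a path in $O_i$ starting at $v_i$ \emph{visible} if the walk from $m_{i-1}$ hits it before leaving $O'_{i-1}$ with probability at least $c_0$. We now choose the absolute constant $c_0$. Run a walk from $v_i$ until it leaves $B(v_i,\rho/2)$, and let $\lambda$ be its loop-erasure up to the first exit from $B(v_i,\rho/8)$. By Lemma \ref{pair}(ii), there is a constant $a>0$ such that an independent walk from any point of $B(v_i,a\rho)$ hits $\lambda$ before leaving $B(v_i,\rho/8)$ with probability at least $3/4$. The walk from $m_{i-1}$ reaches $B(v_i,a\rho)$ inside $O_{i-1}'$ with probability bounded below; call such a bound $2c_0$. By Markov's inequality, $\lambda$ is visible with probability at least $1/2$.

For a visible path $b$, consider the hitting distribution on $b$ of the walk from $m_{i-1}$, killed on leaving $O'_{i-1}$. The \emph{median} of $b$ is the first vertex such that the part of $b$ up to and including it has mass at least $c_0/2$. The part from the median on, which we call the \emph{tail}, also has mass at least $c_0/2$.

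\emph{The chain.} Fix a value $\eta$ of $\eta_r$, with endpoint $u$. Run Wilson's algorithm on the wired graph of $D\setminus\eta$, starting from $v_n,v_{n-1},\dots,v_1$ in this order. Let $b_i$ be the path added from $v_i$. We require that each $b_i$ stays in $O_i$ and is visible, that $b_n$ ends on $\partial D$, and that for $i<n$ the path $b_i$ ends on $b_{i+1}$ at or before its median.

Given that the earlier steps succeed, each step succeeds with probability at least $c(\delta)>0$. Indeed, with probability at least $1/2$ the walk from $v_i$ first produces a visible $\lambda$ as above. If it afterwards avoids $B(v_i,\rho/4)$, then $\lambda$ remains the beginning of $b_i$. For $i=n$, it reaches $\partial D$ inside $O_n\setminus B(v_n,\rho/4)$ with probability at least $c\delta$. For $i<n$, consider the probability of staying in $O_i\setminus B(v_i,\rho/4)$ until hitting $b_{i+1}$, and of hitting it at or before the median. As a function of the starting point, this is harmonic in $O_i\setminus(B(v_i,\rho/4)\cup O_{i+1})$. It is at least $c_0/2$ at $m_i$, so by Harnack's inequality it is at least $c$ on $\partial B(v_i,\rho/2)$.

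Finally, take one random step from $u$, and run the next walk of Wilson's algorithm from there. Put $e=P^u(S[1,\tau_D)\cap\eta=\emptyset)$. With probability at least $e$, this walk reaches $\partial B(z,2r)$ without returning to $\eta$. Since $b_1$ is visible, Harnack's inequality shows that with conditional probability at least $c(\delta)$ the walk then hits $b_1$ while staying in $O_0\cup\{3r/2<|x-z|<|v_0-z|\}$. In that case its branch ends on $\partial D$, and it passes through the tails of $b_2,\dots,b_{n-1}$ before leaving $B(z,9r)$.

The law of a branch does not depend on the order in Wilson's algorithm. By the domain Markov property, we divide the probability of this construction by $e$ to get a lower bound conditional on $\eta_r=\eta$. So, with conditional probability at least $p=c(\delta)^{n+1}$, the path $\eta_{10r}$ has the following property. For each $2\le i<n$, the walk from $m_{i-1}$ hits $\eta_{10r}\cap B(v_i,2\rho)$ before leaving $O_{i-1}$ with probability at least $c_0/2$.

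\emph{Crossing the barrier.} Assume this property. By Harnack's inequality, the walk from any point of $B(m_{i-1},\rho)$ hits $\eta_{10r}\cap B(v_i,2\rho)$ before leaving $B(v_i,2C_4\rho)$ with probability at least $c$. Hence a walk from any point of $\{4r\le|x-z|\le5r\}$ hits $\eta_{10r}$ before moving distance $3C_4\rho$ with probability at least an absolute constant $c_1$. A walk crossing this region has at least $c/\delta$ successive chances to do so. The left side of \eqref{bar} is therefore at most $(1-c_1)^{c/\delta}$, which is less than $\epsilon$ for small $\delta$.
\end{proof}

\subsection{Proof of $\beta<5/3$}

Suppose that $\alpha=\frac13$. Let $Z_r=E(X\mid\eta_r)/E(X)$, which is a martingale along $r=10^k$. By \eqref{mean} and Lemma \ref{third},
\begin{equation}\label{L2}
E(Z_r^2)\le E(X^3)^{2/3}/E(X)^2\le C,
\end{equation}
uniformly in $N$ and $r$.

Let $A_r=\{Y_r\le2C_2Z_r\}$. Since $E(Z_r)=1$ and $E(Y_r)\le C_2$, we have $E(Z_r;A_r)\ge\frac12$. Hence $E(Z_r^2;A_r)\ge\frac14$. Apply Lemma \ref{barrier} with $\epsilon=(40C_2C_3)^{-1}$. If \eqref{bar} holds, then $Y_{10r}\le10\epsilon Y_r$ by the strong Markov property. If $A_r$ also holds, Lemma \ref{cond} gives
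\[
Z_{10r}\le C_3Y_{10r}\le20C_2C_3\epsilon Z_r=Z_r/2 .
\]
As $A_r$ is determined by $\eta_r$, it follows that $E((Z_{10r}-Z_r)^2)\ge p/16$ for $r_0\le r\le N/1000$. Martingale increments are orthogonal, so $E(Z_r^2)\ge c\log N$ at the last of these scales. This contradicts \eqref{L2} for large $N$. \qed

\section{A quadratic form}

In this section we construct the Hilbert space used for the lower bound. Give each tree an independent uniform colour from $\{1,2,3\}$. Let $U_i\subset D$ be the set of vertices of colour $i$, and let $\col(A)$ be the set of colours that occur in $A$. For nonempty $A,A'\subset D$, put
\[
\ell(A)=P(|\col(A)|\ge2),\qquad
q(A,A')=P\big(|\col(A)|\ge2,\ |\col(A')|\ge2,\ |\col(A\cup A')|=3\big).
\]
Here $P$ is $P_D$, or $P_D$ conditioned on the configuration in a subset of $D$. We extend $\ell$ linearly and $q$ bilinearly to formal real combinations $f=\sum_Aa_A[A]$.

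We need the following facts from Br\"and\'en and Huh \cite{BH}. The basis generating polynomial of a matroid is Lorentzian (Theorem 3.10 there). The class of Lorentzian polynomials is closed under products (Corollary 2.32), under nonnegative linear substitutions (Theorem 2.10), and under partial derivatives. The Hessian of a Lorentzian quadratic has at most one positive eigenvalue.

The next proposition extends Theorem 1.1 of \cite{Cai} from vertices to sets. Its main device, multiplication by the polynomial of the dual matroid, is Cai's.

\begin{prop}\label{lor}
For every $f$, we have $q(f,f)\le\ell(f)^2$.
\end{prop}

\begin{proof}
Start from the wired graph, or from its minor if we have conditioned. Replace $\partial$ by three vertices $\partial_1,\partial_2,\partial_3$, and replace each edge to $\partial$ by three edges of weight $\frac13$, one to each $\partial_i$. All other edges have weight $1$. Call the resulting graph $(V,\mathsf E)$. A coloured configuration is a spanning forest $F\subset\mathsf E$ with three components, one containing each $\partial_i$. Its probability is proportional to the product $w(F)$ of its edge weights. These forests are the bases of the graphic matroid in which the $\partial_i$ are identified. By duality,
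\[
p_1(t)=\sum_Fw(F)\prod_{e\in\mathsf E\setminus F}t_e
\]
is Lorentzian.

Add $A_*=\{\partial_1,\partial_2,\partial_3\}$ to our collection of sets, with $\col(A_*)=\{1,2,3\}$. Let $\mathbb R^V_0$ be the space of functions on $V$ with sum zero. Represent an edge $xy$ by $\delta_x-\delta_y\in\mathbb R^V_0$. For each set $A$, take $n$ vectors in the span of $\{\delta_x-\delta_y:x,y\in A\}$, all with algebraically independent coefficients, and call them \emph{marks}. Let $p_2(t,\zeta)$ be the basis generating polynomial of the linear matroid formed by the edges and the marks. It has a variable $t_e$ for each edge and a variable $\zeta_g$ for each mark.

The polynomial $p_1p_2$ is Lorentzian of degree $|\mathsf E|+2$. Differentiate it once in each $t_e$ and then set $t=0$. We obtain the Lorentzian quadratic
\[
\sum_Fw(F)\sum_{\{g,g'\}}\zeta_g\zeta_{g'}\,\mathbf 1\{F\cup\{g,g'\}\text{ is a basis of }\mathbb R^V_0\}.
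\]
The quotient of $\mathbb R_0^V$ by the span of $F$ is the plane $\mathbb R^3_0$, with coordinates indexed by the colours. A mark of $A$ becomes a generic vector in the span of $\{\delta_i-\delta_j:i,j\in\col(A)\}$. So two distinct marks, of $A$ and of $A'$, complete $F$ to a basis exactly on the event that defines $q(A,A')$.

Restrict the Hessian to vectors that are constant on the marks of each set. We find that the matrix $q(A,A')-n^{-1}q(A,A)\mathbf 1\{A=A'\}$ has at most one positive eigenvalue. Letting $n\to\infty$, the same holds for $q$. Finally, $q(A_*,A_*)=1$ and $q(A_*,A)=\ell(A)$. Thus $f-\ell(f)[A_*]$ is $q$-orthogonal to $[A_*]$, and $q$ is nonpositive on it. This is the claim.
\end{proof}

We record three consequences. First, $\ell\otimes\ell-q$ is positive semidefinite. Hence $\|f\|^2:=2\ell(f)^2-q(f,f)$ defines a Hilbert seminorm, and
\begin{equation}\label{cs}
|q(f,g)|\le\|f\|\,\|g\| .
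\end{equation}
Second, $q$ cannot be positive definite on a plane, because every plane meets the kernel of $\ell$. So
\begin{equation}\label{rcs}
q(f,g)^2\ge q(f,f)\,q(g,g)\qquad\text{if }q(f,f)>0\text{ and }q(g,g)>0 .
\end{equation}
Third, $q(A,A)=P(|\col(A)|=3)$. Applying Propositions \ref{lor} and \ref{two} to the conditioned measure, we get
\begin{equation}\label{3col}
P\big(|\col(B(z,r))|=3\mid T_{B(z,r)}\big)\le C(r/R)^{2\alpha}\qquad\text{if }r\le R\text{ and }B(z,R)\subset D .
\end{equation}

The next lemma shows that an arbitrary function of a colour class can be represented by a vector of controlled norm.

\begin{lem}\label{test}
Let $W\subset D$. Let $\Phi$ be a real function on the subsets of $W$ with $\Phi(\emptyset)=0$, $\Phi(W\setminus U)=\Phi(U)$ and $|\Phi|\le1$. There is $f$ with $\|f\|^2\le10\,\ell(W)^2$ such that, for all $x,y\in D$,
\begin{equation}\label{pairing}
q(f,[\{x,y\}])=3E\big(\Phi(U_3\cap W);\ \col(\{x,y\})=\{1,2\}\big).
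\end{equation}
\end{lem}

\begin{proof}
Fix $o\in W$. For nonempty $A\subset W\setminus\{o\}$, let $\chi_A(U)$ be the indicator that $A\cup\{o\}$ meets both $U$ and its complement. If $o\notin U$, then $\chi_A(U)=\mathbf 1\{A\cap U\neq\emptyset\}$. By M\"obius inversion, we can write $\Phi=\sum_Aa_A\chi_A$ on the subsets of $W\setminus\{o\}$. The same formula then holds on all subsets of $W$, by complementation. Put $f=\sum_Aa_A[A\cup\{o\}]$.

Suppose that $x$ and $y$ have different colours, and let $k$ be the remaining colour. The event in $q(A\cup\{o\},\{x,y\})$ then occurs exactly when $\chi_A(U_k)=1$. This gives \eqref{pairing}, by the symmetry of the colours.

Now let $i$ be the colour of $o$, and let $j,k$ be the other two. The indicator of $|\col(A\cup\{o\})|\ge2$ is $\chi_A(U_i)$. The difference $\chi_A(U_i)-\chi_A(U_j)$ is the indicator of $\col(A\cup\{o\})=\{i,k\}$, and similarly with $j$ and $k$ exchanged. Writing $\Phi_i=\Phi(U_i\cap W)$, we get
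\[
\ell(f)=E(\Phi_i),\qquad q(f,f)=E\big(\Phi_i^2-(\Phi_i-\Phi_j)^2-(\Phi_i-\Phi_k)^2\big).
\]
The first integrand vanishes if $W$ has one colour. The second vanishes if $W$ has at most two colours, and it is always at least $-8$. Hence $\|f\|^2\le2\ell(W)^2+8q(W,W)\le10\,\ell(W)^2$.
\end{proof}

\section{Lower bound for $\beta$}

Throughout this section we assume that $\alpha=\frac12$, and we derive a contradiction. We take $D=B(N)$, and $\ell$ and $q$ refer to the unconditioned measure. By \eqref{3col}, if $B(x,r)\subset B(N/2)$ and the event $H$ is determined by $T_{B(x,r)}$, then
\begin{equation}\label{dec}
P\big(H,\ |\col(B(x,r))|=3\big)\le C\,\frac rN\,P(H).
\end{equation}

\subsection{Choosing a cube}

For $x\in B(N/2)$ and $A\subset B(N/2)$, put
\[
e_x=\sum_{y:\,|y-x|=1}[\{x,y\}],\qquad e_A=\avg_{x\in A}e_x .
\]
Lemma \ref{pair}(i) gives $\|e_x\|^2\le2\ell(e_x)^2\le C_5/N$. Three different trees receive three different colours with probability $\frac29$. So \eqref{dom} and Proposition \ref{three} give $q(e_x,e_x)\ge\frac29\pi(2N)\ge c/N$. Since $q(e_x,e_{x'})\ge0$, it follows from \eqref{rcs} that
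\begin{equation}\label{nondeg}
q(e_A,e_A)\ge c/N\qquad\text{for every nonempty }A\subset B(N/2).
\end{equation}
The upper bound on $\|e_x\|^2$ and the lower bound \eqref{nondeg} are of the same order precisely because $\alpha=\frac12$.

\begin{lem}\label{cube}
For every integer $J\ge1$ there are $N$ and a cube $\Lambda$ of side $L\ge4^J$ with the following properties. We have $B(z,3\cdot5^JL)\subset B(N/2)$ for all $z\in\Lambda$. The cube $\Lambda$ divides into $8^J$ cubes $A$ of side $2^{-J}L$, and
\[
\avg_A\|e_A-e_\Lambda\|^2\le25^{-J}/N .
\]
\end{lem}

\begin{proof}
Let $k=\lceil25^JC_5\rceil$. Take a cube of side $2^{(k+1)J}$ containing the origin, and take $N$ much larger than $5^J$ times its side. Let $x$ be uniform in this cube, and let $A_i$ be the dyadic subcube of side $2^{iJ}$ that contains $x$. The vectors $e_{A_{k+1}},e_{A_k},\dots,e_{A_1}$ form a martingale, so
\[
\sum_{i=1}^kE\|e_{A_i}-e_{A_{i+1}}\|^2\le E\|e_{A_1}\|^2\le C_5/N .
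\]
Some term is at most $25^{-J}/N$. For this $i$, take $\Lambda$ to be a value of $A_{i+1}$ for which the conditional expectation of the term is also at most $25^{-J}/N$.
\end{proof}

\subsection{Interfaces and shares}

For each $J$, take $N,\Lambda,L$ as in Lemma \ref{cube}, and fix $z\in\Lambda$. Put $r_j=3\cdot5^jL$ and $W=B(z,r_J)$. Fix $\delta\in(0,1)$ with $C_1\delta^{1/2}\le1/400$. For $0\le j<J$, choose $Y_j\subset\Sh(z,r_j)$ such that every point of this shell is within distance $\delta r_j$ of $Y_j$. We can arrange that $|Y_j|\le1/(2s_0)$, where $s_0>0$ depends only on $\delta$.

The \emph{share} of a set $U$ is
\[
s(U)=\frac1J\sum_{j=0}^{J-1}\frac{|U\cap Y_j|}{|Y_j|}.
\]
Put $s_i=s(U_i)$ and $v_i=|U_i\cap\Lambda|/|\Lambda|$. For $A\subset\Lambda$ and $i\ne j$, define the normalized interface size
\[
I_{ij}(A)=\frac{L^{1/2}}{|A|}\,\#\big\{(x,y):x\in A,\ |x-y|=1,\ \col(\{x,y\})=\{i,j\}\big\},
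\]
and write $I_{ij}=I_{ij}(\Lambda)$. Let $\Lambda^+=\Lambda\cup\partial\Lambda$. We define a measure on $[0,\infty)^3\times[0,1]^6$ by
\[
\mu_J=\frac NL\,P\Big((I_{12},I_{13},I_{23},v_1,v_2,v_3,s_1,s_2,s_3)\in\cdot\ ,\ |\col(\Lambda^+)|=3\Big).
\]
It is invariant under permutations of the colours, and it is carried by $\{s_1+s_2+s_3=1\}$.

\begin{lem}\label{tight}
The following hold, with constants independent of $J$.
\begin{itemize}
\item[(a)] $\int(1+I_{12}^3)\,d\mu_J\le C$ and $\int I_{12}I_{13}\,d\mu_J\ge c$.
\item[(b)] $\mu_J(s_1<s_0)\le C2^{-J}$.
\item[(c)] $\lim_{\epsilon\to0}\limsup_{J\to\infty}\int I_{12}\mathbf 1\{v_1<\epsilon\}\,d\mu_J=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The total mass is bounded by \eqref{dec} in the ball $B(z,3L)$. Take $x_1,x_2,x_3\in\Lambda$ with neighbours $y_1,y_2,y_3$, and let $d_i=\min_{j\ne i}|x_i-x_j|$. The balls $B(x_i,d_i/2)$ are disjoint and lie in $B(z,3L)$. If $x_i$ and $y_i$ have different colours, then they are not joined in the $i$th ball. By Lemma \ref{pair}(i) and \eqref{dec}, the probability that this happens for all $i$ and that $\Lambda^+$ has three colours is at most
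\[
C\frac LN\prod_{i=1}^3(1+d_i)^{-1/2}\le C\frac LN\sum_{i=1}^3(1+d_i)^{-3/2}.
\]
The average of the last sum over $x_1,x_2,x_3$ is at most $CL^{-3/2}$. This bounds the third moment. The lower bound follows from \eqref{nondeg}, since $q(e_\Lambda,e_\Lambda)=6L^{-1}E(I_{12}I_{13})$ and $I_{12}I_{13}>0$ forces three colours in $\Lambda^+$.

(b) Say that $x\in\Lambda^+$ \emph{fails at scale $j$} if $x\nc Y_j$ in $B(z,r_{j+1})$. By Lemma \ref{dense}, this has probability at most $1/400$ given $T_{B(z,r_j)}$. So, given $T_{B(z,r_0)}$, the probability that $x$ fails at $J/2$ or more scales is at most $2^J20^{-J}=10^{-J}$. This event depends on $x$ only through its component in $T_{B(z,r_0)}$. By Lemma \ref{count}, the probability that it occurs for some $x\in\Lambda^+$ is at most $C10^{-J}$.

If it occurs for no such $x$, every colour present in $\Lambda^+$ has share at least $s_0$. The event is determined by $T_W$, so \eqref{dec} gives
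\[
\mu_J(s_1<s_0)\le\frac NL\cdot C\frac{r_J}N\cdot10^{-J}\le C2^{-J}.
\]

(c) Fix a small $\kappa>0$. For neighbours $x\in\Lambda$ and $y$, Lemma \ref{pair}(i) and \eqref{dec} give
\[
P\big(\col(\{x,y\})=\{1,2\},\ |\col(\Lambda^+)|=3\big)\le CL^{1/2}/N .
\]
So the points $x$ within distance $\kappa L$ of the complement of $\Lambda$ contribute at most $C\kappa$ to the limit superior of the integral.

For the other $x$, put $m=\lceil(2\epsilon)^{1/3}L\rceil$, and assume $2\le m\le\kappa L$. Suppose that $\col(\{x,y\})=\{1,2\}$ and $v_1<\epsilon$. Then $x\nc y$ in $B(x,m)$. Moreover, the component of $x$ or of $y$ in $T_{B(x,\kappa L)}$ has fewer than $m^3/2$ vertices, so it misses at least half of the $m^3$ translates of $m\Z^3$. Average over the translates, and apply Lemma \ref{pair}(i), Corollary \ref{grid} and \eqref{dec}. The probability of these events, together with $|\col(\Lambda^+)|=3$, is at most $Cm^{-1/2}(m/\kappa L)^8L/N$. Hence these $x$ contribute at most $C\kappa^{-8}(m/L)^{15/2}$. Let $J\to\infty$, then $\epsilon\to0$, and finally $\kappa\to0$.
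\end{proof}

\subsection{A reflection symmetry}

The next lemma is the place where the choice of $\Lambda$ is used.

\begin{lem}\label{refl}
For every continuous $\varphi:[0,1]\to[-1,1]$,
\[
\lim_{J\to\infty}\int I_{12}\,v_3\,\min(I_{13}+I_{23},1)\,\big(\varphi(s_3)-\varphi(1-s_3)\big)\,d\mu_J=0 .
\]
\end{lem}

\begin{proof}
For $U\subset W$, let $I(U)$ be $L^{1/2}/|\Lambda|$ times the number of pairs $(x,y)$ of neighbours such that $x\in\Lambda$ and exactly one of $x,y$ is in $U$. Then $I(U_3\cap W)=I_{13}+I_{23}$. For $w\in\Lambda$, define
\[
\Phi_w(U)=\min(I(U),1)\times
\begin{cases}
\varphi(s(U))&\text{if }w\notin U,\\
\varphi(1-s(U))&\text{if }w\in U.
\end{cases}
\]
This function satisfies the hypotheses of Lemma \ref{test}. Let $f_w$ be the corresponding vector. By Proposition \ref{two}, $\|f_w\|^2\le C5^JL/N$. By \eqref{pairing}, for $A\subset\Lambda$,
\[
q(f_w,e_A)=3L^{-1/2}E\big(I_{12}(A)\,\Phi_w(U_3\cap W)\big).
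\]
Let $A(w)$ be the subcube in Lemma \ref{cube} that contains $w$. From \eqref{cs} and that lemma, we obtain
\begin{equation}\label{move}
\frac NL\avg_{w\in\Lambda}\Big|E\Big(\big(I_{12}(A(w))-I_{12}\big)\,\Phi_w(U_3\cap W)\Big)\Big|\le C5^{-J/2}.
\end{equation}

We now evaluate the two terms. Write $\psi=\min(I_{13}+I_{23},1)$, and let $a=2^{-J}L$ be the side of $A(w)$. Suppose that $x\in A(w)$ and its neighbour $y$ have the colours $1$ and $2$, and that $w\in U_3$. Then $x\nc y$ in $B(x,a)$, and $B(x,3a)$ has three colours. By Lemma \ref{pair}(i) and \eqref{dec}, this has probability at most $Ca^{1/2}/N$. Therefore
\[
\frac NL\,E\big(I_{12}(A(w));\ w\in U_3\big)\le C(a/L)^{1/2}=C2^{-J/2}.
\]
Since $\avg_wI_{12}(A(w))=I_{12}$, it follows that
\[
\frac NL\avg_wE\big(I_{12}(A(w))\,\Phi_w(U_3\cap W)\big)=\frac NL\,E\big(I_{12}\,\psi\,\varphi(s_3)\big)+O(2^{-J/2}).
\]
On the other hand, by the definition of $v_3$,
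\[
\avg_wE\big(I_{12}\,\Phi_w(U_3\cap W)\big)=E\Big(I_{12}\,\psi\,\big((1-v_3)\varphi(s_3)+v_3\varphi(1-s_3)\big)\Big).
\]
Insert these two formulas into \eqref{move}. Since $I_{12}\psi>0$ forces three colours in $\Lambda^+$, the lemma follows.
\end{proof}

\subsection{Proof of $\beta>3/2$}

By Lemma \ref{tight}(a), a subsequence of $\mu_J$ converges weakly to a finite measure $\mu$. The third moment bound makes $I_{12}$ and $I_{12}I_{13}$ uniformly integrable. The measure $\mu$ is invariant under permutations of the colours, and $s_1+s_2+s_3=1$ holds $\mu$-almost everywhere. Lemma \ref{tight} and the portmanteau theorem give
\begin{equation}\label{limit}
\mu(I_{12}>0,\ I_{13}>0)>0,\qquad\mu(s_1<s_0)=0,\qquad\mu(I_{12}>0,\ v_1=0)=0 .
\end{equation}

Let $\mathcal A=\{I_{12}>0,\ I_{13}+I_{23}>0\}$, which has positive measure. Let $t$ be the essential infimum of $s_3$ on $\mathcal A$. By \eqref{limit} and symmetry, $v_3>0$ almost everywhere on $\mathcal A$. So the finite measure
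\[
d\nu=I_{12}\,v_3\,\min(I_{13}+I_{23},1)\,d\mu
\]
has the same null sets as the restriction of $\mu$ to $\mathcal A$. By Lemma \ref{refl}, $s_3$ and $1-s_3$ have the same distribution under $\nu$. Hence the essential supremum of $s_3$ on $\mathcal A$ is $1-t$. Using the symmetry between colours $1$ and $2$, we conclude that
\begin{equation}\label{last}
\mu\big(I_{12}>0,\ I_{13}>0,\ s_3>1-t-s_0\big)>0 .
\end{equation}

The set $\{I_{12}>0,\ I_{13}>0\}$ is contained in $\mathcal A$, and it is invariant under exchanging colours $2$ and $3$. So $s_2\ge t$ almost everywhere on it. Since also $s_1\ge s_0$, we have $s_1+s_2+s_3>1$ almost everywhere on the event in \eqref{last}. This is a contradiction, so $\alpha\ne\frac12$. Together with Section 3, this proves Theorem \ref{main}. \qed

\section{Discussion}

We first deduce Corollary \ref{cor:int}. The computation is the one in Section 5.1 of \cite{Cai}, where a logarithm is lost because $\beta=3/2$ is allowed.

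\begin{proof}[Proof of Corollary \ref{cor:int}]
Let $\lambda$ be the infinite LERW up to its first exit from $B(n)$, and let $Q=\{w\in\Z^3:|w-(n/2,0,0)|_\infty<n/1000\}$. Proposition 3.16 of \cite{ACHS}, in the form used in \cite{Cai}, states that for distinct $w,w'\in Q$,
\[
P(w\in\lambda)\ge cn^{\beta-3},\qquad P(w,w'\in\lambda)\le Cn^{\beta-3}|w-w'|^{\beta-3}.
\]
Let $Z$ be the number of vertices of $Q$ that lie on two independent copies of $\lambda$. Then $E(Z)\ge cn^{2\beta-3}$. Since $2\beta-4>-1$,
\[
E(Z^2)\le E(Z)+Cn^{2\beta-3}\sum_{k\le n}k^{2\beta-4}\le CE(Z)^2 .
\]
The Paley--Zygmund inequality finishes the proof.
\end{proof}

One would like to determine $\beta$, or at least to replace $3/2$ and $5/3$ by explicit numbers close to $1.624$. We have not achieved this. Both of our arguments depend on the unspecified constants in \eqref{es}. In addition, the barrier in Lemma \ref{barrier} has very small probability, and the share $s_0$ in Section 5 is very small, so tracking the constants would give only minute gains. A useful numerical bound along these lines would need a good estimate on the variance of $\log X$ per scale for the upper bound, and on the shares of three trees conditioned to meet a small ball for the lower bound.

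\end{document}
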